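# Estimating the Weight of Euclidean Matchings in Subpolynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Points of a $\Delta\times\Delta$ grid are inserted and deleted in a stream. We show that, for any fixed $\varepsilon>0$, the weight of a minimum weight perfect matching of the final set can be $(1\pm\varepsilon)$-estimated in one pass, using $\Delta^{o(1)}$ bits. As far as we know, not even a constant factor was previously achievable in this much space. The proof shows that at most scales a grid cell interacts with the rest of the matching through a single bit, and that a dynamic program with two states per node can be estimated by importance sampling.

## 1. Introduction

**Matchings in geometric graphs.** A set of $n$ points or disks describes a graph that may have $\Theta(n^2)$ edges. Geometry often lets one match in such a graph without listing its edges. For disk intersection graphs, see Bonnet *et al.* [BCM20] and Har-Peled and Yang [HY22].

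**Estimation.** Har-Peled and Yang also showed that the *size* of a maximum matching can be estimated faster than their algorithms compute it. They cut the plane into cells, discard the disks that are cut, and solve a small importance sample of the cells. Maximum cardinality matchings of explicit graphs have since been reported to be computable in almost linear time [Ope26]. This leaves memory as the main resource that an estimator can save. We ask how little of the input it has to retain, and we study this for the minimum weight problem, in which the cells are not independent.

**Minimum weight matchings.** Here one pairs up $n$ points in the plane, minimizing the total Euclidean length. This can be done exactly in $O(n^{3/2}\log^5 n)$ time [Var98], and approximately in near linear time [Aro98, VA99]. These algorithms store all the points.

**Geometric streams.** Indyk [Ind04] introduced the model in which points of a $\Delta\times\Delta$ grid are inserted and deleted, and only a small summary is kept. He studied spanning trees, $k$-median, facility location, matching and bichromatic matching. The first three now have $(1+\varepsilon)$-approximations in the plane in polylogarithmic space [FIS08, FS05, CLMS13].

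For the two matching problems, Indyk obtained an $O(\log\Delta)$-approximation. Andoni *et al.* [ADIW09] obtained an $O(1/\delta)$-approximation for bichromatic matching in roughly $\Delta^\delta$ space, and their decomposition adapts to the uncolored problem. We know of no better tradeoff for either problem.

**Why sampling cells is not enough.** Place $n$ points on a line, with gaps $1,2,1,2,\dots,1$. The optimal matching uses the short gaps. Adding one point beyond each end forces it to use all the long gaps instead, which roughly doubles its weight. A small cell cannot tell which of the two inputs it belongs to.

Arora's dynamic program [Aro98] handles this by storing a value for every boundary condition of a cell. But that table is computed from the tables of *all* the children of the cell, and a small summary cannot hold them.

### 1.1. Our results

We give an approximation scheme that uses subpolynomial space; see Theorem 6.3 and Table 1.1.

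| Problem | Quality | Space | Ref |
|---|---|---|---|
| Matching | $O(\log\Delta)$ | $\log^{O(1)}\Delta$ | [Ind04] |
| Bichromatic matching | $O(1/\delta)$ | $\Delta^{\delta}\log^{O(1)}\Delta$ | [ADIW09] |
| Matching | $1\pm\varepsilon$ | $2^{O(\log^{12/13}\Delta\,\log\log\Delta)}$ | Theorem 6.3 |

*Table 1.1: Estimating the weight in one pass, with insertions and deletions. In the last row $\varepsilon$ is fixed.*

The summary is a linear sketch over $\mathbb F_2$. Its construction has four parts.

**(A) A rough solution.** A hierarchy of $B$ grids yields an $O(B)$-approximate solution whose pieces can be sampled (Section 3). This is the decomposition of [Ind07, ADIW09], taken modulo two.

**(B) Two states per cell.** The rough and optimal solutions differ by a set of curves. By a theorem of Jones [Jon90], at a random scale the long curves cross almost every cell they meet inside one thin strip. Where this strip matters, the rough solution reveals it, and only the parity of the number of crossings is unknown. This gives a dynamic program with two states per cell (Section 4).

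**(C) Estimating a two-state program.** Coarse estimates for all the children of a node, and better estimates for a few sampled children, give a better estimate for the node. The error shrinks by a factor of $2/3$ per round, whatever the depth of the tree (Section 5). The pattern of boosting a coarse estimator follows Saks and Seshadhri [SS17], who used it for longest increasing subsequences. Sampling recursively in a tree also appears in [AKO10].

**(D) The sketch.** Everything the estimator reads can be recovered from a small linear sketch (Section 6).

We do not reach polylogarithmic space, which remains open, and the method does not cover bichromatic matching. Our bound counts the bits kept during the stream. The final computation uses exhaustive search and exact real arithmetic, and we do not bound its running time.

## 2. Preliminaries

### 2.1. Notations

The stream is fixed in advance. It defines a multiset of even size in $\{0,\dots,\Delta-1\}^2$, and $T$ is the set of points of odd multiplicity. We write $\oplus$ for symmetric difference and $\#X$ for cardinality. Squares are axis-parallel and half-open. For a square $Q$, let $3Q$ be the concentric square with three times its side.

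Fix $\varepsilon\in(0,1)$, an integer $B\ge2$, and a sufficiently large integer constant $C$. Constants hidden by $O(\cdot)$ in the error analysis do not depend on $C$. Let $\eta$ be the largest power of two not exceeding $\varepsilon/(CB^2)$. Let $\kappa$ be the smallest positive multiple of $\eta^{-6}$ with $2^{\kappa B}\ge2\Delta$. Set
$$K=2^\kappa,\qquad k=2CB\kappa,\qquad t=16k/\eta^2,\qquad R=\lceil\log_{3/2}(1/\eta)\rceil .$$
Since $\kappa\ge(CB^2)^6$, the numbers $k$, $t$, $R$ and $1/\eta$ are at most $\kappa^2$, and every quantity of the form $\kappa^{O(B)}$ below is at most $K$.

### 2.2. Background on matchings

For a finite set $X\subset\mathbb R^2$ of even size, $\tau(X)$ is the minimum weight of a perfect matching of $X$.

A *chain* $\Gamma$ is a finite multiset of segments. Its total length is $|\Gamma|$. Its *boundary* $\partial\Gamma$ is the set of points that are endpoints of an odd number of its segments. The sum of chains is their multiset union, so $\partial(\Gamma+\Gamma')=\partial\Gamma\oplus\partial\Gamma'$.

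Subdividing a segment changes neither length nor boundary, and we do so freely. For a convex region $Q$, the chain $\Gamma\cap Q$ is obtained by clipping every segment to $Q$. Every point of $\partial(\Gamma\cap Q)$ lies in $\partial\Gamma$ or on the border of $Q$.

**Lemma 2.1.** *A chain $\Gamma$ splits into closed polygonal curves and $\#\partial\Gamma/2$ open ones, whose ends are the points of $\partial\Gamma$. Consequently, $\tau(\partial\Gamma)\le|\Gamma|$, and $\tau(X\oplus Y)\le\tau(X)+\tau(Y)$ for all even sets $X,Y$.*

*Proof.* The first claim is the decomposition of a multigraph into trails. Straightening the open curves gives a matching of $\partial\Gamma$. For the last claim, apply this to the sum of optimal matchings of $X$ and $Y$. ∎

In particular, coinciding points can be matched to each other, so the quantity to be estimated is $\tau(T)$.

### 2.3. Curves are mostly flat

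We use one direction of the analyst's traveling salesman theorem.

**Theorem 2.2** ([Jon90]). *Let $S\subset\mathbb R^2$ be compact and connected, and fix a dyadic grid. For a dyadic square $Q$, let $\beta(Q)$ be the width of the thinnest strip containing $S\cap3Q$, divided by the side of $Q$. Then, summing over the dyadic squares of all sizes,*
$$\sum_Q\beta(Q)^2\,\mathrm{side}(Q)=O(\mathrm{length}(S)).$$

### 2.4. Sampling and sparse recovery

**Lemma 2.3** ([BR94]). *Let $k\ge4$ be even, and let $X$ be a sum of $k$-wise independent variables in $[0,1]$. Then $\Pr[|X-\mathbb EX|\ge a]\le8\big((k\,\mathbb EX+k^2)/a^2\big)^{k/2}$. In particular, if $m\ge\max(k,\mathbb EX)$, then $|X-\mathbb EX|<\sqrt{8km}$ except with probability $8\cdot2^{-k}$.*

The next lemma is provided by the parity check matrix of a BCH code [MS77].

**Lemma 2.4.** *For all $n$ and $Z$, there is an explicit linear map from $\mathbb F_2^n$ to $\mathbb F_2^{O(Z\log n)}$ that is injective on vectors with at most $Z$ ones. Each column of its matrix can be generated in $O(Z\log n)$ space.*

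## 3. A rough solution and its cells

### 3.1. The rough solution

Translate the input by $(\frac12,\frac12)$ plus a uniformly random vector of $\{0,\dots,K^B/2-1\}^2$. It now lies in $[0,K^B)^2$. For $i=0,\dots,B$, divide this square into *boxes of level $i$*, of side $K^i$. Let $T_i$ be the set of centers of the level $i$ boxes that contain an odd number of points of $T$. Thus $T_0=T$ and $T_B=\emptyset$.

From now on, boxes have level at least one. The *pattern* of a level $i$ box $P$ is the vector of $K^2$ bits describing $T_{i-1}\cap P$. It determines the even set $(T_{i-1}\oplus T_i)\cap P$. Let $N_P$ be a minimum weight matching of this set, with ties broken by a fixed rule. Let $N^i$ be the sum of $N_P$ over the boxes of level $i$, and let $N^{B+1}$ be empty. The *rough solution* and its length are
$$N=N^1+\dots+N^B,\qquad W=|N|.$$

**Lemma 3.1.** *We have $\partial N=T$, $\tau(T)\le W$, and $\mathbb E[W]\le5B\,\tau(T)$. For a level $i$ box $P$, every segment of $N_P$ has length at least $K^{i-1}/2$, and $|N_P|\le K^{i+2}$.*

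*Proof.* The boundaries $\partial N^i=T_{i-1}\oplus T_i$ telescope, so $\partial N=T$ and $\tau(T)\le W$. The matching $N_P$ joins at most $K^2+1$ points of $P$, at pairwise distances at least $K^{i-1}/2$. This gives the last claim.

To bound $|N^i|$, take an edge $pq$ of an optimal matching of $T$. If $p$ and $q$ lie in the same level $i$ box, join the centers of their squares of level $i-1$. This costs at most $|pq|+\sqrt2K^{i-1}$, and costs nothing if the two centers coincide. Otherwise, join each of these two centers to the center of its own level $i$ box, at total cost at most $\sqrt2K^i$.

In each box $P$, the resulting chain has the same boundary as $N_P$. The grid of level $i$ separates $p$ and $q$ with probability at most $\sqrt2|pq|/K^i$. So the expected cost for $pq$ is at most $5|pq|$, and $\mathbb E|N^i|\le5\tau(T)$. ∎

### 3.2. Measuring the rough solution

For a square $A$, let $\mu_j(A)=|(N^1+\dots+N^j)\cap A|$. Give the boxes $k$-wise independent uniform *priorities* $\xi_P\in(0,1]$. For a power of two $\lambda$, a level $i$ box $P$ is *$\lambda$-sampled* if $\xi_P\le q_P$, where $q_P=\min(1,\lambda K^i)$.

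For $w\in[K^{-11B},K^{4B}]$, let $\lambda(w)$ be the least power of two that is at least $K^{24}/w$. The *$w$-estimate* of $\mu_j(A)$ is the sum of $|N_P\cap A|/q_P$ over the $\lambda(w)$-sampled boxes of level at most $j$.

**Lemma 3.2.** *With probability at least $0.99$, the following holds for all $w$, all $j$, and all squares $A\subseteq[-K^B,2K^B]^2$ with integer corners. If $\mu_j(A)\le w$, then its $w$-estimate has error at most $w/K^{10}$.*

*Proof.* Let $\lambda=\lambda(w)$, so that $\mu_j(A)\le2K^{24}/\lambda$. Boxes with $q_P=1$ cause no error. Any other box contributes at most $K^2/\lambda$, by Lemma 3.1. Rescale by this quantity and apply Lemma 2.3 with $m=2K^{22}$. The error is at most
$$4\sqrt k\,K^{13}/\lambda\le K^{14}/\lambda\le w/K^{10}.$$
A union bound over the $K^{O(B)}$ triples $(\lambda,j,A)$ finishes the proof. ∎

Until the end of Section 4, fix $N$, and fix priorities for which Lemma 3.2 holds.

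### 3.3. Cells

The dynamic program runs on a second hierarchy, chosen independently of the boxes. Its *root*, of level $B+1$, is the square $[0,2K^B)^2-o$, where $o$ is uniform in $\{0,\dots,K^B-1\}^2$.

Independently for each $j=1,\dots,B$, choose a side length $s_j$ as follows.

1. Split $(K^{j-1},K^j]$ into $1/\eta$ *windows* $(L,L']$ with $L'=K^\eta L$, and pick one uniformly.
2. Pick $s_j$ uniformly among the powers of two in $[L/\eta^3,\ \eta L']$. There are $\kappa\eta-4\log_2(1/\eta)+1\ge\eta^{-5}/2$ of them.

The *cells of level $j$* divide the root into squares of side $s_j$. The cells form a tree, in which a node has at most $K^4$ children. For a cell $v$ of level $j$, put
$$O_v=N^j\cap v,\qquad N_v=(N^1+\dots+N^j)\cap v,\qquad\mu(v)=|N_v|.$$
Then $N_v=O_v+\sum_cN_c$. Here and below, $c$ ranges over the children of $v$.

Divide each cell $c$ of level $j\le B$ into $\eta^{-2}$ *tiles* of side $\eta s_j$. The twelve outermost rings of tiles form the *margin* of $c$, and the remaining tiles are *inner*. Let $\mathrm{marg}(c)$ be the length of $N_c$ in the margin. Over the choice of $o$, a fixed point lies in the margin of its level $j$ cell with probability at most $48\eta$. Hence
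$$\mathbb E\Big[\sum_{c\text{ of level }j}\mathrm{marg}(c)\Big]\le48\eta W.\tag{3.1}$$

### 3.4. Weights and ports

We assign weights from the top down. Start with $w=K^{3B}$, which is at least $W$. Halve $w$ as long as the $w$-estimate of $\mu(\mathrm{root})=W$ is at most $w/3$. By Lemma 3.2, this preserves $W\le w$. If $w$ drops below $1$, then $T=\emptyset$ and the answer is zero. Otherwise, the process stops with $W\le w\le4W$, and this value is $w(\mathrm{root})$.

For a child $c$ of $v$, let
$$w(c)=\big(\text{the }w(v)\text{-estimate of }\mu(c)\big)+w(v)/K^{10}.$$
A cell $v$ of level $j$ is *crowded* if $w(v)>K^{j+5}$.

Let $c$ be a cell of level $j$ whose parent $v$ is not crowded. An inner tile $A$ of $c$ is *heavy* if the $w(v)$-estimate of $\mu_j(A)$ is at least $\eta^3s_j$. If $c$ has a heavy tile, its *ports* $a_c,b_c$ are a farthest pair among the centers of its heavy tiles, with ties broken by a fixed rule. The two ports may coincide. No other cell has ports.

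Weights and ports of level $j$ do not depend on the choices made for the levels below $j$.

**Lemma 3.3.** *The following hold.*

1. *$\mu(v)\le w(v)$, $\;w(c)\ge w(v)/K^{10}$, and $\sum_cw(c)\le(1+1/B)w(v)$. The weights on any one level sum to at most $12W$.*
2. *In a level $j$ cell whose parent is not crowded, a heavy tile has $\mu_j\ge\eta^3s_j/2$. Every other inner tile has $\mu_j\le2\eta^3s_j$.*
3. *At most $2W/K^{j-1}$ cells of level $j$ have ports.*

*Proof.* (1) Suppose that $\mu(v)\le w(v)$. Lemma 3.2 gives $\mu(c)\le w(c)\le\mu(c)+2w(v)/K^{10}$. Sum this over the at most $K^4$ children, and use induction. For the last claim, $(1+1/B)^B\cdot4W\le12W$.

(2) The error of the estimate is at most $K^{j+6}/K^{10}$, whereas $\eta^3s_j\ge K^{j-1}$.

(3) By (2), a cell with ports has $\mu(c)\ge K^{j-1}/2$. ∎

## 4. Two states per cell suffice

### 4.1. The dynamic program

A cell $v$ has the *states* $0$ and $1$. Let $X_v^0=\emptyset$. Let $X_v^1=\{a_v\}\oplus\{b_v\}$ if $v$ has ports, and $X_v^1=\emptyset$ otherwise. The true cost of $v$ in state $x$ is
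$$\tau_v(x)=\tau(\partial N_v\oplus X_v^x).$$
So in state $0$ the cell optimizes its part of the rough solution, and in state $1$ it also carries a path between its ports.

For a vector $\sigma$ of states of the children, define
$$g_v(x,\sigma)=\tau\Big(\partial O_v\oplus X_v^x\oplus\bigoplus_cX_c^{\sigma_c}\Big),\qquad f_v(x)=\min_\sigma\Big[g_v(x,\sigma)+\sum_cf_c(\sigma_c)\Big].\tag{4.1}$$
Cells of level $1$ have no children, and for them $f_v=\tau_v$.

### 4.2. Analysis

**Lemma 4.1.** *We have $f_v(x)\ge\tau_v(x)$ and $|f_v(x)-\tau(X_v^x)|\le\mu(v)$. The second bound remains true if some of the chains $O_v$ in (4.1) are replaced by empty chains.*

*Proof.* The set $\partial N_v\oplus X_v^x$ is the symmetric difference of the set matched in $g_v(x,\sigma)$ and the sets $\partial N_c\oplus X_c^{\sigma_c}$. Lemma 2.1 and induction give the first claim. It follows that $\tau(X_v^x)\le f_v(x)+\mu(v)$. Giving state $0$ to all proper descendants shows that $f_v(x)\le\tau(X_v^x)+\mu(v)$. If some chains $O_v$ are emptied, the same argument applies to what is left of $N$. ∎

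The next lemma is the geometric core of the paper. It shows that descending one level costs little.

**Lemma 4.2.** *Fix $o$ and the choices for the levels above $j$. Let $v$ be a cell of level $j+1$, let $x$ be a state, and put*
$$Y=\partial O_v\oplus X_v^x,\qquad\Lambda=w(v)+\tau_v(x)+K^j\,\#Y.$$
*For each choice of the window and side of level $j$, there is a vector $\sigma$ such that*
$$g_v(x,\sigma)+\sum_c\tau_c(\sigma_c)\le\tau_v(x)+2\sum_c\mathrm{marg}(c)+\mathrm{err},$$
*where $\mathrm{err}\ge0$ and $\mathbb E[\mathrm{err}]=O(\eta\Lambda)$.*

*Proof.* Let $H=N_v-O_v$. Let $M$ be an optimal matching of $\partial N_v\oplus X_v^x$, and let $\Gamma=H+M$. Then $\partial\Gamma=Y$ and $|\Gamma|+K^j\#Y\le\Lambda$. Split $\Gamma$ into curves by Lemma 2.1. None of this depends on the window $(L,L']$ or on $s=s_j$.

A closed curve is *short* if its length is at most $L$, and *medium* if its length is in $(L,L']$. All other curves, including all open ones, are *long*. The windows are disjoint, so the medium curves have expected total length at most $\eta\Lambda$.

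Let $S$ be the sum of the long curves. It depends on the window but not on $s$, and $\partial S=Y$. There are at most $|\Gamma|/L'+\#Y\le\Lambda/L'$ long curves.

**Accounting.** For each child $c$, we will choose a state $\sigma_c$ and a part $\Gamma_c$ of $\Gamma\cap c$. Let $M_c$ be the part of $M$ in $\Gamma_c$, and let $U_c$ be the part of $N_c$ that is not in $\Gamma_c$. Put
$$e_c=\tau(\partial\Gamma_c\oplus X_c^{\sigma_c}).$$
We have
$$\partial N_c\oplus\partial\Gamma_c=\partial(U_c+M_c),\qquad Y\oplus\bigoplus_c\partial\Gamma_c=\partial\Big(\Gamma-\sum_c\Gamma_c\Big).$$
Lemma 2.1 therefore gives
$$\tau_c(\sigma_c)\le|U_c|+|M_c|+e_c,\qquad g_v(x,\sigma)\le|M|+\sum_c\big(|U_c|-|M_c|+e_c\big).$$
Adding these up,
$$g_v(x,\sigma)+\sum_c\tau_c(\sigma_c)\le\tau_v(x)+2\sum_c\big(|U_c|+e_c\big).\tag{4.2}$$

**Good and bad children.** A child is *touched* if it meets $S$. A curve of length $l$ meets $O(1+l/s)$ cells, so $O(\Lambda/s)$ children are touched. A touched child $c$ is *good* if all of the following hold, and *bad* otherwise.

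- (i) The cell $v$ is not crowded.
- (ii) The interior of $c$ contains no point of $Y$.
- (iii) The set $S\cap3c$ lies within distance $\eta s$ of some line $\ell$.
- (iv) The part of $N_c$ at distance more than $\eta s$ from $S$ has length less than $\eta^3s/2$.

We claim that
$$\mathbb E\big[s\cdot\#\{\text{bad children}\}\big]=O(\eta\Lambda).\tag{4.3}$$

If (i) fails, then all the children together contribute at most $K^j\cdot K^4\le w(v)/K^2\le\eta\Lambda$. At most $\#Y$ children violate (ii), and $s\,\#Y\le\eta K^j\#Y\le\eta\Lambda$.

For (iii), repeatedly join two connected components of $S$ at distance less than $L'$ by a shortest segment. This happens at most $\Lambda/L'$ times, so the resulting set has length at most $2\Lambda$. Its components are at distance at least $L'$ from each other, so each square $3c$ meets at most one of them. If $c$ violates (iii), then $\beta(c)\ge\eta$ for that component.

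The cells for all values of $s$ belong to one dyadic grid. By Theorem 2.2, applied to each component, the sides of all the cells violating (iii), over all values of $s$, sum to $O(\Lambda/\eta^2)$. There are at least $\eta^{-5}/2$ equally likely values of $s$. So these cells contribute $O(\eta^3\Lambda)$ to (4.3).

For (iv), every point of a touched child is within distance $2s$ of $S$. A child violating (iv) thus contains a part of $H$, of length at least $\eta^3s/2$, whose distance from $S$ is in $(\eta s,2s]$. A fixed point of $H$ has this property for $O(\log(1/\eta))$ values of $s$. So these children contribute $O(\eta^{-3}\cdot\eta^5\log(1/\eta)\cdot|H|)=O(\eta\Lambda)$. This proves (4.3).

**Choosing $\Gamma_c$ and $\sigma_c$.** Every $\Gamma_c$ includes the short curves that lie entirely in $c$. They add nothing to $\partial\Gamma_c$. There are three cases.

*The child is untouched, or is good and has no ports.* Add nothing more, and set $\sigma_c=0$. Then $e_c=0$.

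*The child is bad.* Add $S\cap c$, and set $\sigma_c=0$. Each point of $\partial\Gamma_c$ is on the border of $c$ or in $Y\cap c$. Move the latter points to the border, and pair everything along the border. This shows that $e_c\le4s+s\,\#(Y\cap c)$.

*The child is good and has ports $a,b$.* By (iv) and Lemma 3.3(2), every heavy tile contains a point within $\eta s$ of $S$. By (iii), its center is within $3\eta s$ of $\ell$. Let $\pi$ be the coordinate along $\ell$, oriented so that $\pi(a)\le\pi(b)$. The center $z$ of a heavy tile satisfies
$$\pi(z)-\pi(a)\le|za|\le|ab|\le\pi(b)-\pi(a)+6\eta s,$$
and the symmetric inequality holds at the other end. So all the heavy tiles lie in the slab
$$\Sigma=\{p:\ \pi(a)-7\eta s\le\pi(p)\le\pi(b)+7\eta s\}.$$

Add $S\cap c\cap\Sigma$ to $\Gamma_c$. By (iii), each of its points is within $11\eta s$ of the segment $ab$. This segment is at distance at least $12\eta s$ from the border of $c$, so the added chain avoids the border. Together with (ii), this shows that $\partial\Gamma_c$ lies on the two lines bounding $\Sigma$.

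By (iii), $\partial\Gamma_c$ therefore consists of two groups, each on a segment of length $2\eta s$. One group is within $11\eta s$ of $a$, and the other is within $11\eta s$ of $b$. The sizes of the groups have the same parity, since $\#\partial\Gamma_c$ is even. Let $\sigma_c$ be this parity. Pair the points of each group along its segment, and join a leftover point to the nearby port. This gives $e_c\le26\eta s$.

**Summing up.** Consider a piece of $U_c$, according to the curve it lies on.

- If the curve is short, then it leaves $c$. Its length is at most $L\le\eta s$, so the piece is in the margin.
- If the curve is long, then $c$ is good, and the piece is in the margin or in an inner tile that is not heavy. By Lemma 3.3(2), such tiles hold length at most $2\eta s$ in total.
- Otherwise, the curve is medium.

Hence
$$\sum_c(|U_c|+e_c)\le\sum_c\mathrm{marg}(c)+|\text{medium curves}|+28\eta s\cdot\#\{\text{good}\}+4s\cdot\#\{\text{bad}\}+s\,\#Y.$$
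Each of the last four terms has expectation $O(\eta\Lambda)$. Substituting in (4.2) proves the lemma. ∎

**Lemma 4.3.** *We always have $f_{\mathrm{root}}(0)\ge\tau(T)$. Over the choice of the cells, $\mathbb E[f_{\mathrm{root}}(0)]\le\tau(T)+O(\eta B)W$.*

*Proof.* The first claim is Lemma 4.1. For the second, give the root state $0$, and assign states $x_v$ level by level, using Lemma 4.2. The states of level $j+1$ do not depend on the choices for level $j$.

Let $V_j$ be the sum of the resulting values $g_v$ over the cells above level $j$, plus the sum of $\tau_v(x_v)$ over the cells of level $j$. Then $V_{B+1}=\tau(T)$ and $V_1\ge f_{\mathrm{root}}(0)$.

We bound the sum of the numbers $\Lambda$ over level $j+1$. A segment of $N^{j+1}$ has length $l\ge K^j/2$, and the cells of level $j+1$ have side at least $K^j$. So they cut it into at most $3+2l/K^j\le8l/K^j$ pieces. With Lemma 3.3(3), the sets $Y$ have total size at most $20W/K^j$. With Lemma 3.3(1), the numbers $\Lambda$ sum to at most $32W+V_{j+1}$.

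Lemma 4.2 and (3.1) now give
$$\mathbb E[V_j+W]\le(1+O(\eta))\,\mathbb E[V_{j+1}+W].$$
Iterate this $B$ times, using $\eta B\le1$ and $\tau(T)\le W$. ∎

## 5. Estimating a two-state dynamic program

This section uses no geometry. Consider a tree with levels $1,\dots,B+1$ and $K^{O(B)}$ nodes. Let the local costs $g_v$ be arbitrary, and let $f_v$ be given by the recursion in (4.1). Write $D_v=f_v(1)-f_v(0)$.

Assume that the nodes have positive weights $w(v)$ and initial guesses $d_v$, such that
$$\sum_cw(c)\le(1+1/B)w(v),\qquad0\le f_v(0)\le w(v),\qquad|D_v-d_v|\le2w(v).\tag{5.1}$$
The weight of the root is known. *Opening* a node $v$ reveals the function $g_v$, and the numbers $w(c)$ and $d_c$ for all its children.

With $\phi_v(x)=\min_\sigma[g_v(x,\sigma)+\sum_c\sigma_cD_c]$, the recursion becomes
$$D_v=\phi_v(1)-\phi_v(0),\qquad f_v(0)=\phi_v(0)+\sum_cf_c(0).\tag{5.2}$$

### 5.1. One node

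A minimum over exponentially many vectors $\sigma$ cannot in general be estimated from a few children, but a linear function can. The next lemma linearizes $D_v$ using coarse estimates $y_c$. It picks one vector for each state of $v$, and rewards the two vectors for disagreeing.

**Lemma 5.1.** *Suppose that, for every child $c$ of $v$,*
$$|D_c-y_c|\le3r_c,\qquad|D_c-z_c|\le2r_c,\qquad|z_c-y_c|\le r_c.$$
*Let $G(x,\sigma)=g_v(x,\sigma)+\sum_c\sigma_cy_c$, and let the pair $(\sigma^0,\sigma^1)$ minimize*
$$G(0,\sigma^0)+G(1,\sigma^1)-\sum_cr_c|\sigma_c^1-\sigma_c^0|.$$
*Then $|D_v-\widehat D|\le2\sum_cr_c$, where*
$$\widehat D=G(1,\sigma^1)-G(0,\sigma^0)+\sum_c(\sigma_c^1-\sigma_c^0)(z_c-y_c).$$

*Proof.* Let $\sigma$ attain $\phi_v(0)$. Put $\alpha=\sigma^1-\sigma$ and $\gamma=\sigma^1-\sigma^0$. Comparing the pair $(\sigma^0,\sigma^1)$ with $(\sigma,\sigma^1)$ gives
$$G(0,\sigma)\ge G(0,\sigma^0)+\sum_cr_c(|\alpha_c|-|\gamma_c|).$$
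Bounding $\phi_v(1)$ by its value at $\sigma^1$, we obtain
$$D_v-\widehat D\le\sum_c\Big[\alpha_c(D_c-y_c)-\gamma_c(z_c-y_c)-r_c|\alpha_c|+r_c|\gamma_c|\Big].$$
Each term is at most $2r_c$:

- If $\alpha_c=\gamma_c=0$, the term is zero.
- If only $\alpha_c$ is nonzero, the term is at most $3r_c-r_c$.
- If only $\gamma_c$ is nonzero, the term is at most $r_c+r_c$.
- If both are nonzero, then they are equal, because there are only two states. The term is then $\pm(D_c-z_c)$.

Exchanging the two states of $v$ gives the same bound for $\widehat D-D_v$. ∎

### 5.2. The algorithm

Every node $c$ other than the root has a uniform *coin* $\zeta_c\in(0,1]$. Coins on the same level are $k$-wise independent, and different levels are independent. For a child $c$ of $v$, let $p_c$ be the least power of two that is at least $\min(1,\,t\,w(c)/w(v))$. The child is *selected* if $\zeta_c\le p_c$.

Let $\delta_h=(2/3)^h$. For a node of level $j$, let $\omega(v)=2(1+2/B)^jw(v)$. Then $2w(v)\le\omega(v)\le30w(v)$, and
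$$\sum_c\omega(c)\le\Big(1-\frac1{B+2}\Big)\omega(v).\tag{5.3}$$

Define estimates $D_v^h$ for $h=0,\dots,R$, starting with $D_v^0=d_v$. For $h\ge1$, do the following.

1. Put $y_c=D_c^{h-1}$ and $r_c=\delta_h\omega(c)/2$. Choose $(\sigma^0,\sigma^1)$ as in Lemma 5.1, with ties broken by a fixed rule.
2. Let $z_c$ be the point of $[y_c-r_c,\,y_c+r_c]$ closest to $D_c^h$.
3. Set
$$D_v^h=G(1,\sigma^1)-G(0,\sigma^0)+\sum_{c\text{ selected}}\frac{(\sigma_c^1-\sigma_c^0)(z_c-y_c)}{p_c}.$$

Finally, let $F_v$ be the point of $[0,w(v)]$ closest to
$$\min_\sigma\Big[g_v(0,\sigma)+\sum_c\sigma_cD_c^R\Big]+\sum_{c\text{ selected}}\frac{F_c}{p_c}.$$

These quantities are defined for all nodes. The algorithm outputs $F_{\mathrm{root}}$, and evaluates only what this requires. In particular, it computes $z_c$ only for selected children.

### 5.3. Analysis

**Lemma 5.2.** *The path from the root to any opened node contains at most $R$ unselected nodes, not counting the root. With probability at least $0.99$,*
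$$|F_{\mathrm{root}}-f_{\mathrm{root}}(0)|=O(\eta B)\,w(\mathrm{root}).$$

*Proof.* The recursion enters an unselected child only when it passes from $F$ to $D^R$, or from $D^h$ to $D^{h-1}$. Evaluating $D^0$ opens nothing. This gives the first claim.

Fix $v$ and $h$, and condition on the coins of the levels below the children of $v$. This determines every $y_c$, $z_c$ and $F_c$, and the pair $(\sigma^0,\sigma^1)$. Children with $p_c=1$ cause no sampling error.

In the sum defining $D_v^h$, each remaining term has absolute value at most $r_c/p_c\le\delta_h\omega(v)/t$. The absolute values of the expectations of the terms add up to at most $\delta_h\omega(v)$. Rescale, and apply Lemma 2.3 with $m=2t$ to the positive and the negative terms separately. Since $\sqrt{16kt}=\eta t$, the sampling error is at most $2\eta\delta_h\omega(v)$. In the same way, the sampling error in $F_v$ is at most $\eta w(v)$. By a union bound, these estimates hold for all $v$ and $h$ with probability at least $0.99$.

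We now prove that $|D_v^h-D_v|\le\delta_h\omega(v)$, by induction on the level. For $h=0$ this is (5.1). For $h\ge1$, the hypothesis for the children gives $|D_c-y_c|\le3r_c$ and $|D_c-D_c^h|\le2r_c$. So the interval $[D_c-2r_c,\,D_c+2r_c]$ contains $D_c^h$ and meets $[y_c-r_c,\,y_c+r_c]$. It therefore contains $z_c$. Lemma 5.1 applies, and by (5.3),
$$|D_v^h-D_v|\le\delta_h\sum_c\omega(c)+2\eta\delta_h\omega(v)\le\delta_h\omega(v).$$

Since $\delta_R\le\eta$, equation (5.2) yields
$$|F_v-f_v(0)|\le\eta\,\omega(v)+\eta\,w(v)+\sum_c|F_c-f_c(0)|.$$
The error at the root is thus $O(\eta)\sum_vw(v)=O(\eta B)\,w(\mathrm{root})$. ∎

## 6. The sketch

The weights, and hence the selected cells, are known only when the stream ends. The sketch therefore prepares for every possible sequence of sampling rates.

### 6.1. The algorithm

Before the stream, choose the translation, the cells, the priorities and the coins. Priorities and coins are compared only with powers of two of size at least $K^{-O(B)}$. So $O(B\kappa)$ bits of precision suffice, and all the randomness fits in $\kappa^{O(1)}$ bits.

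A *filter* consists of

- a level $j\in\{1,\dots,B+1\}$,
- one of the possible values $\lambda$ of $\lambda(w)$, and
- powers of two $p_j,\dots,p_B\in[K^{-10},1]$.

There are $\kappa^{O(B)}\le K$ filters.

A level $j$ cell *passes* the filter if, for $i=j,\dots,B$, the level $i$ cell containing it has coin at most $p_i$. The filter *retains* a box if the box has level at most $j$, is $\lambda$-sampled, and meets a passing cell. This does not depend on the input.

For each filter, consider the vector of all patterns, with the patterns of the boxes it does not retain replaced by zeros. The sketch stores the image of this vector under the map of Lemma 2.4, with $Z=K^{10R+32}$.

Inserting or deleting a point flips one bit in each of $B$ patterns, so the images can be maintained. The sketch is linear over $\mathbb F_2$, and has $K^{O(R)}$ bits.

At the end of the stream, compute $w(\mathrm{root})$ as in Section 3.4. Then run the algorithm of Section 5.2 on the program (4.1), with $d_v=\tau(X_v^1)$, and with $O_v$ replaced by the empty chain whenever $v$ is crowded.

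### 6.2. Analysis

Call a filter *light* if $\lambda W\prod_ip_i\le K^{10R+25}$.

**Lemma 6.1.** *With probability at least $0.99$, for every light filter, the patterns of all the retained boxes can be recovered from the sketch.*

*Proof.* Fix the translation and the cells. This determines which filters are light. By Lemma 3.1, a level $i$ box with a nonzero pattern has $K^i\le2K|N_P|$. So the expected number of $\lambda$-sampled boxes with nonzero patterns is at most $2K\lambda W$.

A box of level at most $j$ meets at most $4K^2$ cells of level $j$. Each of them passes with probability $\prod_ip_i$, independently of the priorities. Hence a light filter retains at most $8K^{10R+28}$ nonzero patterns in expectation.

By Markov's inequality and a union bound over the filters, with probability at least $0.99$, no light filter retains more than $800K^{10R+29}$ nonzero patterns. Each pattern has $K^2$ bits, so each of the corresponding vectors has at most $Z$ ones. ∎

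**Lemma 6.2.** *If the events of Lemmas 3.2 and 6.1 hold, then the final computation can be carried out from the sketch.*

*Proof.* While searching for $w(\mathrm{root})$ we have $W\le w$. So the filter of level $B+1$ with $\lambda=\lambda(w)$ is light, and it provides the $w$-estimate.

Suppose that the algorithm opens a cell $v$ of level $j$. It already knows the weights along the path from the root to $v$, and the ports of $v$. Use the filter of level $j$ with $\lambda=\lambda(w(v))$ and the following rates. For each cell $c$ on the path, other than the root, the rate at its level is $p_c$ if $c$ is selected, and $1$ otherwise. The cell $v$ passes this filter.

Let $c'$ be the parent of such a cell $c$. If $c$ is selected, its rate is at most $2t\,w(c)/w(c')$. Otherwise, its rate is $1\le K^{10}w(c)/w(c')$, by Lemma 3.3(1). The second case occurs at most $R$ times, by Lemma 5.2. The ratios telescope, and so
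$$\lambda W\prod_ip_i\le\frac{2K^{24}}{w(v)}\cdot W\cdot(2t)^BK^{10R}\,\frac{w(v)}{w(\mathrm{root})}\le K^{10R+25}.$$

The filter is therefore light. We obtain $N_P$ for every $\lambda$-sampled box $P$ of level at most $j$ that meets $v$. This determines the weights and ports of the children of $v$.

If $v$ is not crowded, then $\lambda K^j\ge1$. All boxes of level $j$ are then sampled, so we also obtain $O_v$. If $v$ is crowded, $O_v$ is not needed. In both cases we have everything that opening $v$ must reveal. ∎

### 6.3. The result

**Theorem 6.3.** *Let $\varepsilon\in(0,1)$, and let $B\ge2$ be an integer. There is a randomized one-pass algorithm that, under insertions and deletions of points of a $\Delta\times\Delta$ grid, maintains*
$$2^{\,O\left(\left(\frac{\log\Delta}{B}+\frac{B^{12}}{\varepsilon^6}\right)\log\frac B\varepsilon\right)}$$
*bits, including its random seed. If the final multiset has even size, then with probability at least $0.9$ the algorithm outputs a $(1\pm\varepsilon)$-approximation to the weight of its minimum weight perfect matching.*

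*In particular, for fixed $\varepsilon$, taking $B=\Theta(\log^{1/13}\Delta)$ gives $2^{O(\log^{12/13}\Delta\,\log\log\Delta)}=\Delta^{o(1)}$ bits.*

*Proof.* The space is $K^{O(R)}$, where $\log_2K=O(B^{-1}\log\Delta+B^{12}/\varepsilon^6)$ and $R=O(\log(B/\varepsilon))$.

Let $f$ be the program (4.1), and let $\tilde f$ be the program in which $O_v$ is emptied for crowded cells. A crowded cell of level $j$ meets at most four boxes of level $j$, so $|O_v|\le4K^{j+2}\le\eta\,w(v)$. Emptying $O_v$ changes each value of $g_v$ by at most $|O_v|$, by Lemma 2.1. On the event of Lemma 3.2, we therefore have
$$|\tilde f_{\mathrm{root}}(0)-f_{\mathrm{root}}(0)|=O(\eta B)W.$$
On the same event, Lemmas 3.3 and 4.1 show that $\tilde f$ satisfies (5.1). Moreover, $\tilde f$ and the weights are independent of the coins.

Each of the following fails with probability at most $0.01$, the third and fourth conditionally on the second.

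1. $W\le500B\,\tau(T)$, by Lemma 3.1 and Markov's inequality.
2. The event of Lemma 3.2.
3. $0\le f_{\mathrm{root}}(0)-\tau(T)\le O(\eta B)W$, by Lemma 4.3 and Markov's inequality.
4. $|F_{\mathrm{root}}-\tilde f_{\mathrm{root}}(0)|=O(\eta B)W$, by Lemma 5.2.
5. The event of Lemma 6.1.

If all five hold, then the algorithm outputs $F_{\mathrm{root}}$, by Lemma 6.2. Its error is $O(\eta B)W=O(\eta B^2)\,\tau(T)$, which is at most $\varepsilon\,\tau(T)$ when $C$ is large enough. ∎

**Remark.** Since the sketch is linear, adding the sketches of $T$ and $T'$, computed with the same seed, gives an estimate of $\tau(T\oplus T')$. Working modulo two is also what confines the method to the uncolored problem. In Lemma 4.2, any number of curves can be reconnected along the border of a cell at cost $O(s)$, and only the parity of the curves in a strip matters. Both facts fail for bichromatic matchings.
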